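\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1.4in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\NS}{NS}

\title{Dominating O'Grady Tenfolds via Symmetric Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

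\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every hyperk\"ahler manifold of $K3^{[5]}$-type with a polarization of square $24$ and divisibility $4$ admits a dominant rational map of degree $1024$ onto a manifold of OG10-type. These manifolds form a locally complete family of dimension twenty. Its very general member has Picard number one, and for this member the map is neither a quotient by a finite group nor an isogeny of Lagrangian fibrations.
\end{abstract}

\section{Introduction}

A hyperk\"ahler manifold with a Lagrangian fibration has many dominant rational maps to other hyperk\"ahler manifolds, given by multiplication along the fibres (see e.g.\ \cite{Go}). Without a fibration such maps are rare, and several questions on their existence are listed as open in \cite{JS}. Voisin constructed a self-map of degree $16$ of the variety of lines $F$ of a cubic fourfold \cite{Voi1}, and a map of degree six from $F\times F$ to the Lehn--Lehn--Sorger--van Straten eightfold \cite{Voi2}. Two further constructions join different deformation types. Mongardi, Rapagnetta and Sacc\`a exhibited certain OG6 manifolds as rational quotients of manifolds of $K3^{[3]}$-type \cite{MRS}. Floccari showed that every sixfold of generalized Kummer type has a rational quotient of $K3^{[3]}$-type \cite{Fl}, see also \cite{FF}.

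For O'Grady's tenfolds \cite{OG}, the only such maps that we know of come from Lagrangian fibrations. For instance, squaring line bundles on the genus five curves of a K3 surface of degree two maps a manifold of $K3^{[5]}$-type onto one of OG10-type. Here the source has Picard number at least two. This leaves the following question: \emph{can a manifold of $K3^{[5]}$-type and Picard number one dominate a manifold of OG10-type?} We answer it affirmatively. All varieties are complex, and $q$ denotes the Beauville--Bogomolov form.

\begin{thm}\label{main}
Let $X$ be a hyperk\"ahler manifold of $K3^{[5]}$-type with a primitive ample class $H$ of square $q(H)=24$ and divisibility $4$.
\begin{enumerate}[(a).]
\item There are a projective manifold $Y$ of OG10-type and a dominant rational map $\phi:X\dashrightarrow Y$ of degree $2^{10}$.
\item Suppose that $X$ has Picard number one, so that it has no rational Lagrangian fibration. Then $\phi$ has no non-trivial deck transformation, $Y$ has Picard number two, and $Y$ does have a rational Lagrangian fibration.
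\end{enumerate}
\end{thm}

A dominant rational map identifies the rational transcendental lattices of source and target. Since the second Betti numbers are $23$ and $24$, the Picard numbers in (b) are the smallest possible. We should say that we have not seen the question above in print, and that the theorem does not decide the problems on self-maps posed in \cite{JS}.

The main idea is to extend an object by its dual. Let $S$ be a double plane with covering involution $\iota$, and put $DF:=\iota^*F^\vee[1]$. This duality was used to construct relative Prym varieties in \cite{MT,ASF}. The space $\Ext^1(DF,F)=H^0(S,F\otimes\iota^*F)$ carries an involution. For a suitable Mukai vector, the Lefschetz formula forces a non-zero invariant class to exist. The corresponding extension is a point of O'Grady's singular moduli space.

This gives $\phi$ only on special members of the family. However, these members are dense in moduli, and the degree of the linear system defining $\phi$ does not depend on $S$. The theorem then follows by a boundedness argument in Section~\ref{sec4}.

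\section{Review on lattices, stability conditions and duality}

In this section we choose a dense set of periods that come from double planes. We then fix a stability condition on each of these surfaces that is preserved by $D$.

\subsection{Lattices and periods.}
Let $\Lambda=U^{\oplus4}\oplus E_8(-1)^{\oplus2}$, and let $e_i,f_i$ be the standard basis of the $i$-th hyperbolic plane. Put
\[
v:=e_1+f_1,\qquad h:=e_2+3f_2,\qquad w:=v+h,\qquad \eta:=h-3v .
\]
Then $v^2=2$, $h^2=6$, $w^2=8$, $\eta^2=24$ and $(v,h)=(w,\eta)=0$. The sublattice $\Pi:=\Z v\oplus\Z h$ is primitive, and $T:=\Pi^\perp$ has signature $(2,20)$ and determinant $12$. As $\eta=w-4v$ and $\Lambda\to\Pi^*$ is onto, $\eta$ has divisibility $4$ in $w^\perp$. A \emph{root} is a vector of square $-2$.

Let $\cM$ be the moduli space of the pairs $(X,H)$ in Theorem~\ref{main}. It is normal and quasi-projective of dimension $20$. It is also irreducible. Indeed, $H^2(X,\Z)$ is canonically the orthogonal complement of a vector $w'$ of square $8$ in a copy of $\Lambda$. The connected component of $(X,H)$ is determined by the isometry class of the pair formed by the saturation of $\Z w'+\Z H$ and its element $H$ \cite[Section 2]{Ap}. Divisibility $4$ means that, up to the sign of $w'$, this saturation is generated by $w'$ and $(w'-H)/4$. So the pair is always isometric to $(\Pi,\eta)$.

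Let $\Omega:=\{\omega\in\PP(T\otimes\mathbb C):\omega^2=0,\ (\omega,\bar\omega)>0\}$. Each $\omega\in\Omega$ defines a Hodge structure of K3 type on $\Lambda$, with algebraic part $N:=\Lambda\cap\omega^\perp$. The lattice $N\cap T$ is negative definite.

\begin{dfn}
The period $\omega$ is \emph{good} if:
\begin{enumerate}[(G1)]
\item every non-zero $x\in N\cap T$ has $x^2<-1224$;
\item $N\cap v^\perp$ contains a hyperbolic plane $U$ such that $N\cap v^\perp\cap U^\perp$ has no root;
\item there is an $x\in N$ with $(x,w)=1$.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{dense}
Good periods are dense in $\Omega$ for the Euclidean topology.
\end{lemma}

\begin{proof}
Condition (G1) fails only on a locally finite union of hyperplane sections. So it suffices to find a point satisfying (G2) and (G3) in any non-empty open set $O\subset\Omega$. The negative definite planes in $T_\R$ that are orthogonal to some point of $O$ form a non-empty open subset $O'$ of the Grassmannian. Let $\pr:v^\perp_\R\to T_\R$ be the orthogonal projection.

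Take a vector $t$ of square $-6$ in a plane of $O'$, so that $h+t$ is isotropic. The vector $5f_2+e_3\in v^\perp$ is primitive and isotropic, and pairs to $5$ with $h$. By weak approximation on the isotropic quadric of $v^\perp_\Q$, at the places $\infty,2,5$, there is a primitive isotropic $e\in v^\perp$ whose line is close to that of $h+t$, with
\[
(e,h)\equiv5\pmod{10}.
\]
Hence $\pr(e)$ lies in a rational plane $Q\in O'$. Choose $0\ne y\in T\cap Q$ orthogonal to $\pr(e)$.

We have $v^\perp\cong U^{\oplus3}\oplus E_8(-1)^{\oplus2}\oplus\langle-2\rangle$. A primitive vector of divisibility two in this lattice has square $-2$ modulo $8$, so there is an $f\in v^\perp$ with $(e,f)=1$. For every integer $m$, the vectors $e$ and $f+my$ span a hyperbolic plane $U_m$, and $\pr(U_m\otimes\R)$ tends to $Q$ as $m\to\infty$. Fix $m$ large, put $U:=U_m$, and let $\omega$ be a very general point of $O$ orthogonal to $U$. Then $N_\Q=\Pi_\Q+U_\Q$ has rank four.

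Condition (G3) holds because $(e,w)$ is odd and $(v,w)=2$. The lattice $N\cap v^\perp\cap U^\perp$ has rank one and contains the projection $c$ of $h$ to $U^\perp$. If $e,f'$ is a standard basis of $U$, then
\[
c^2=6-2(h,e)(h,f')\equiv1\pmod5 .
\]
No number of the form $-2j^2$ is congruent to $1$ modulo $5$. This proves (G2).
\end{proof}

For a K3 surface $S$, let $\widetilde H(S,\Z)$ be the Mukai lattice, with pairing $((r,c,s),(r',c',s'))=cc'-rs'-r's$.

\begin{lemma}\label{surface}
Let $\omega$ be good. There are a double cover $S\to\PP^2$ branched over a smooth sextic and a Hodge isometry $\Lambda\cong\widetilde H(S,\Z)$ with the following properties.
\begin{enumerate}[(a).]
\item $v=(0,A,0)$, where $A$ is the pullback of a line, and $h=(r,c,s)$ with $r>0$.
\item Every root $\delta\in N\cap v^\perp$ of positive rank has $(\delta,h)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lattice $N\cap v^\perp$ is hyperbolic. Reflections in its roots are Hodge isometries of $\Lambda$ that fix $v$ and preserve its positive cone. Take $U$ as in (G2), with a standard basis $e,f$ such that $(e,h)>0$. Replace $(U,e,f)$ by a translate under these reflections for which the positive integer $(e,h)$ is minimal. For a root $\delta\in N\cap v^\perp$ we have $(s_\delta e,h)=(e,h)+(e,\delta)(\delta,h)$, and $(\delta,h)\neq0$ by (G1). Thus $(\delta,e)>0$ implies $(\delta,h)>0$.

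By surjectivity of the period map, $U^\perp$ is Hodge isometric to $H^2(S,\Z)$ for a K3 surface $S$, and we may arrange that $v$ maps to a nef class $A$. By (G2) no $(-2)$-curve is orthogonal to $A$. So $A$ is ample and not unigonal, and $|A|$ defines the double cover. Extend the isometry by $e\mapsto(0,0,-1)$ and $f\mapsto(1,0,0)$. The rank of a vector $x$ is then $(x,e)$, which gives (a) and (b).
\end{proof}

\subsection{Stability conditions and moduli.}
From now until the end of Proposition~\ref{special}, we fix a good period and a surface $S$ as in Lemma~\ref{surface}. Put $\beta:=c/r$ and $\tau:=\sqrt3/r$. Since $cA=0$ and $c^2-2rs=6$, we have $e^{\beta+i\tau A}=(h+i\sqrt3\,v)/r$. The corresponding central charge is
\begin{equation}\label{Z}
Z(x)=\tfrac1r\big((h,x)+i\sqrt3\,(v,x)\big).
\end{equation}
By Lemma~\ref{surface}(b), no root of positive rank has $Z(\delta)\in\R_{\le0}$. By \cite[Propositions 10.3 and 11.2]{Br}, there is therefore a unique stability condition $\sigma=(Z,\mathcal P)$ on $D^b(S)$ for which all skyscraper sheaves are stable of phase one. We write $\mathcal A=\mathcal P(0,1]$ for its heart. The classes $v+h$, $v$, $v-h$ have phases $\frac16$, $\frac12$, $\frac56$.

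\begin{lemma}\label{small}
If $E$ is $\sigma$-stable and $|Z(E)|\le2|Z(w)|$, then the Mukai vector of $E$ lies in $\Pi$. In particular $\sigma$ is generic for $w$ and for $2v$.
\end{lemma}

\begin{proof}
Write the Mukai vector as $x=x_\Pi+x_T$ over $\Q$. By \eqref{Z}, $|Z(x)|^2=6x_\Pi^2/r^2$, so $x_\Pi^2\le4w^2=32$. Stability gives $x^2\ge-2$, so $x_T^2\ge-34$. Since $6\Pi^*\subset\Pi$, the vector $6x_T$ lies in $N\cap T$. Its square is at least $-1224$, so it vanishes by (G1). Finally, $Z$ is injective on $\Pi_\R$. Hence the stable factors of a semistable object of class $w$ or $2v$ have proportional classes.
\end{proof}

For a variety $B$, a perfect complex $\cE$ on $S\times B$ and $x\in N$, put
\[
\theta_\cE(x):=-c_1\big(Rp_*(\cE\otimes x^\vee)\big)\in H^2(B,\Q).
\]
Here $p$ is the projection to $B$, and $x$ is viewed as a $K$-theory class. If the fibres of $\cE$ have Mukai vector $u$ and $L$ is a line bundle on $B$, then
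\begin{equation}\label{twist}
\theta_{\cE\otimes L}(x)=\theta_\cE(x)+(x,u)\,c_1(L).
\end{equation}

Let $X:=M_\sigma(w)$ and $M:=M_\sigma(2v)$ be the moduli spaces of semistable objects of $\mathcal A$. We use the following results.

\begin{thm}[\cite{BM1,BM2,MZ,LS,Ra}]\label{moduli}
For $u=w$ or $2v$, there is a Mukai homomorphism $\theta_u:u^\perp\to H^2(M_\sigma(u),\Z)$. If $\cE$ is a family of semistable objects with classifying map $g$, then $g^*\theta_u(x)=\theta_\cE(x)$ for $x\in N\cap u^\perp$. Moreover:
\begin{enumerate}[(a).]
\item $X$ is a projective manifold of $K3^{[5]}$-type, $\theta_w$ is a Hodge isometry, and $H:=\theta_w(\eta)$ is ample.
\item $M$ is an irreducible normal projective tenfold, and $\ell:=\theta_{2v}(h)$ is ample. The blowup $\pi:Y\to M$ of its reduced singular locus is a manifold of OG10-type, and $\pi^*\theta_{2v}$ preserves the quadratic forms. The exceptional prime divisor $\Sigma$ has $q(\Sigma)=-6$ and $q(\Sigma,\pi^*\ell)=0$.
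\item On both $X$ and $Y$, every $\alpha\in H^2$ satisfies $\int\alpha^{10}=945\,q(\alpha)^5$.
\end{enumerate}
\end{thm}

\noindent Up to positive factors, $H$ and $\ell$ are the Bayer--Macr\`i classes of $\sigma$, as one reads off from \eqref{Z}. Note that $(X,H)$ is a point of $\cM$ with period $\omega$. By (G3) there is a universal family $\cF$ on $S\times X$.

\subsection{The duality.}
Let $\iota$ be the covering involution of $S$. It fixes $A$ and acts by $-1$ on $A^\perp\subset H^2(S,\Z)$. Hence $D:=\iota^*(-)^\vee[1]$ acts on $\Lambda$ by $+1$ on $v$ and by $-1$ on $v^\perp$. In particular $Dw=v-h$.

\begin{lemma}\label{dual}
If $E$ is $\sigma$-stable of phase $\varphi$, then $DE$ is $\sigma$-stable of phase $1-\varphi$.
\end{lemma}

\begin{proof}
The categories $D(\mathcal P(1-\varphi))$ form the slicing of a stability condition with central charge $x\mapsto-\overline{Z(Dx)}$. By \eqref{Z} this charge equals $Z$. Since $D(\cO_z[-1])=\cO_{\iota(z)}$ for $z\in S$, all skyscraper sheaves are stable of phase one. By uniqueness, this stability condition is $\sigma$.
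\end{proof}

We apply $D$ to families by the same formula. Serre duality along $p$ gives
\begin{equation}\label{thetaD}
\theta_{D\cF}(x)=\theta_\cF(-Dx).
\end{equation}

\section{Families of symmetric extensions}

In this section we show that non-split extensions of $DF$ by $F$ are semistable. We then single out the symmetric ones and put them in a family.

\begin{lemma}\label{semistable}
Let $F\in X$.
\begin{enumerate}[(a).]
\item $\Ext^i(DF,F)=0$ unless $i=1$ or $2$.
\item If $0\to F\to G\to DF\to0$ is a non-split extension in $\mathcal A$, then $G$ is $\sigma$-semistable of class $2v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{dual}, $F$ and $DF$ are stable of phases $\frac16$ and $\frac56$. Together with Serre duality this gives (a).

For (b), the Harder--Narasimhan factors of $G$ have phases in $[\frac16,\frac56]$. So each of their stable factors $E$ satisfies
\[
|Z(E)|\le2\,\mathrm{Im}\,Z(E)\le2\,\mathrm{Im}\,Z(G)=2|Z(w)|.
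\]
By Lemma~\ref{small} and the bound on phases, $E$ has class $av+bh$ with integers $a\ge1$ and $|b|\le a$. These classes add up to $2v$. If $G$ is not semistable, it therefore has exactly two such factors, and a stable subobject $E$ of class $v-h$. The composition $E\to DF$ is a map between stable objects of the same phase. If it is an isomorphism, the extension splits. If it is zero, then $E\subset F$, which contradicts the stability of $F$.
\end{proof}

Represent $\cF$ by a bounded complex of vector bundles. Exchanging the factors, with the Koszul sign, makes $\cF\otimes\iota^*\cF$ an $\iota$-equivariant complex on $S\times X$. Taking eigenspaces gives a decomposition
\[
Rp_*R\mathcal Hom(D\cF,\cF)[1]=Rp_*(\cF\otimes\iota^*\cF)=K^+\oplus K^-,
\]
which commutes with derived base change. An extension class is \emph{symmetric} if it lies in the summand $\Ext^1(DF,F)^+$ defined by $K^+$.

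\begin{prop}\label{K}
The complex $K^+$ is isomorphic to a complex of vector bundles $d:V_0\to V_1$ in degrees $0$ and $1$. It has rank one, and $c_1(K^+)=\theta_\cF(4v-h)$.
\end{prop}

\begin{proof}
The first claim follows from Lemma~\ref{semistable}(a). We compute the sum and the difference of the Chern characters of $K^\pm$.

The rank of $K^+\oplus K^-$ is $-\chi(DF,F)=(v-h,v+h)=-4$. As $H^1(X,\Q)=0$, the K\"unneth decomposition and Grothendieck--Riemann--Roch give, for any $F\in X$,
\[
c_1(K^+\oplus K^-)=2\,c_1\big(Rp_*(\cF\otimes\iota^*F)\big)=2\,\theta_\cF(v-h).
\]
The last equality holds because $\iota^*F=(DF)^\vee[1]$.

The fixed locus of $\iota$ is a smooth curve $C\in|3A|$. Its normal bundle is $K_C$, on which $\iota$ acts by $-1$. Over $C\times X$, the difference of the two eigenspaces of $\cF\otimes\iota^*\cF$ is the Adams operation $\psi^2(\cF|_{C\times X})$. The Lefschetz--Riemann--Roch formula \cite{BFQ} reads
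\[
\ch(K^+)-\ch(K^-)=p_*\left(\ch\big(\psi^2\cF|_{C\times X}\big)\,\frac{\td(C)}{1+e^{-K_C}}\right).
\]
On the curve $C$ the fraction equals $(1-\frac12K_C)/(2-K_C)=\frac12$. Moreover $\ch_j\psi^2=2^j\ch_j$. So the difference of the ranks is $c_1(F)\cdot3A=3(v,w)=6$, and the difference of the first Chern classes is
\[
2\,p_*\big(3A\cdot\ch_2(\cF)\big)=6\,\theta_\cF(v).
\]
Hence $K^+$ has rank $\frac12(-4+6)=1$ and first Chern class $\theta_\cF(v-h)+3\,\theta_\cF(v)$.
\end{proof}

The dimension of $\Ext^1(DF,F)^+$ may jump with $F$. We therefore parametrize non-split extensions by maps from line bundles to the complex $K^+$, rather than to its cohomology sheaf. This device is taken from H.~Chen \cite[Section 3]{Ch}, who adapted Lange's universal families \cite{La}.

Let $\PP(V_0)$ be the bundle of lines in $V_0$. Let $P\subset\PP(V_0)$ be the zero scheme of the map $\cO(-1)\to V_1$ induced by $d$, and let $b:P\to X$ be the projection. The fibre of $b$ over $F$ is $\PP\big(\Ext^1(DF,F)^+\big)$. It is non-empty, since $K^+$ has rank one. Put $\zeta:=c_1(\cO(1))$.

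\begin{lemma}\label{family}
Sending an extension to its middle term defines a morphism $g:P\to M$. For every $x\in N\cap v^\perp$,
\begin{equation}\label{pull}
g^*\theta_{2v}(x)=2\,b^*\theta_\cF(x)+(x,h)\,\zeta .
\end{equation}
\end{lemma}

\begin{proof}
On $P$ the tautological inclusion is a map of complexes $\cO(-1)\to Lb^*K^+$. By base change and adjunction it defines a triangle on $S\times P$,
\[
\cF_P\to\cG\to(D\cF)_P\otimes\cO(-1)\to\cF_P[1].
\]
Its restriction to a closed point of $P$ is the corresponding non-split extension. By Lemma~\ref{semistable}(b), $\cG$ is a family of semistable objects of class $2v$. Formula \eqref{pull} follows from \eqref{twist} and \eqref{thetaD}, because $-Dx=x$ and $(x,Dw)=-(x,h)$.
\end{proof}

\section{The map onto O'Grady's tenfold}\label{sec4}

We first treat a good period, keeping the notation above.

\begin{prop}\label{special}
For general $F\in X$, the space $\Ext^1(DF,F)^+$ is one-dimensional. The resulting rational map $\phi:X\dashrightarrow M$ is dominant of degree $2^{10}$, and
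\[
\phi^*\ell=8H-6\Delta
\]
for an effective, possibly zero, divisor $\Delta$.
\end{prop}

\begin{proof}
Over a dense open subset of $X$, the map $b$ is a $\PP^m$-bundle for some $m\ge0$. Let $P_0$ be the closure of this bundle, with its reduced structure. By (G2) there is a non-zero $\kappa\in N\cap T$, and $\kappa^2<0$. Formula \eqref{pull} gives $g^*\theta_{2v}(\kappa)=2\,b^*\theta_w(\kappa)$. It also shows that $g^*\ell$ restricts to $6\zeta$ on the fibres of $b$. Therefore
\[
\int_{P_0}g^*\big(\theta_{2v}(\kappa)^{10}\,\ell^m\big)=2^{10}\cdot6^m\cdot945\,(\kappa^2)^5\ne0 .
\]
As $\dim M=10$, this forces $m=0$, and $g|_{P_0}$ is generically finite and surjective. By Theorem~\ref{moduli} we have $\int_M\theta_{2v}(\kappa)^{10}=945\,(\kappa^2)^5$. So the degree is $2^{10}$.

The sheaf $\mathcal L:=\ker d$ is now reflexive of rank one, hence a line bundle. The cokernel of $d$ is torsion, so its first Chern class is an effective divisor $\Delta$, and
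\[
c_1(\mathcal L)=c_1(K^+)+\Delta=\theta_\cF(4v-h)+\Delta .
\]
Since $V_0/\mathcal L$ is torsion-free, $\mathcal L$ is a subbundle of $V_0$ outside codimension two. There it defines a section of $b$, along which $\zeta=-c_1(\mathcal L)$. By \eqref{pull},
\[
\phi^*\ell=2\,\theta_\cF(h)-6\,\theta_\cF(4v-h)-6\Delta=8\,\theta_w(h-3v)-6\Delta. \qedhere
\]
\end{proof}

To let the period vary, we need a uniform polarization on $Y$.

\begin{lemma}\label{ample}
There is a positive integer $n$, independent of the good period, such that $L:=n\,\pi^*\ell-\Sigma$ is ample on $Y$.
\end{lemma}

\begin{proof}
By \cite{AV1,AV2}, the K\"ahler cone of $Y$ is a chamber cut out of the positive cone by hyperplanes $z^\perp$, for certain integral classes $z\in\NS(Y)$ with $-C_0\le q(z)<0$. The constant $C_0$ depends only on the deformation type.

The class $L_t:=t\,\pi^*\ell-\Sigma$ has positive square for $t>1$, and it is ample for $t\gg0$. Suppose that $q(z,L_t)=0$ for one of the classes $z$ and some $t>1$. Then $q(z,\pi^*\ell)\ne0$, since otherwise $z$ would be orthogonal to every $L_t$. The projection of $z$ to the plane spanned by $\pi^*\ell$ and $\Sigma$ has square
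\[
\tfrac16\,q(z,\pi^*\ell)^2(1-t^2)\le\tfrac16(1-t^2).
\]
The orthogonal complement of this plane in $\NS(Y)$ is negative definite, so $t^2\le6C_0+1$. Any $n>\sqrt{6C_0+1}$ therefore works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(a). We first prove the statement on a dense Zariski open subset of $\cM$, and then specialize.

The pairs $(X,H)$ attached to good periods are Zariski dense in $\cM$. Indeed, the period map $\cM\to\Omega/O(T)$ is algebraic by Borel's theorem. So the periods of a proper closed subset of $\cM$ are nowhere dense in $\Omega$, and Lemma~\ref{dense} applies.

For good periods, the polarized manifolds $(X,H)$ and $(Y,L)$ have fixed Hilbert polynomials. By Matsusaka's big theorem, there is a fixed $j$ such that $|jH|$ and $|jL|$ embed all of them in fixed projective spaces. Sections of $jL$ are sections of $jn\ell$. By Proposition~\ref{special}, the map $X\dashrightarrow Y$ is thus given by a subsystem of $|8jnH|$. Hence its graph $\Gamma$ is an integral subvariety of bounded degree in the product of the two projective spaces. It follows that all the triples $(X,Y,\Gamma)$ are parametrized by points of a single scheme $B$ of finite type.

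Consider the following conditions on a point of $B$: the first variety is smooth and is a member of $\cM$ embedded by $|jH|$; the second is a manifold of OG10-type; and $\Gamma$ is integral, of degree one over the first and of degree $2^{10}$ over the second. They define a constructible subset of $B$. Its image in $\cM$ is constructible and Zariski dense, so it contains a dense open subset $\cM^\circ$.

Now let $(X_0,H_0)\in\cM$ be arbitrary. Choose a smooth polarized family $\mathcal X$ over a smooth pointed curve, with special fibre $X_0$ and general fibre in $\cM^\circ$. After a finite base change and shrinking, the punctured curve lifts to $B$. We obtain a family of maps $X_t\dashrightarrow Y_t$ of degree $2^{10}$ for $t\ne0$.

For very general $t$, pullback identifies the rational transcendental lattices of $Y_t$ and $X_t$, since both are irreducible Hodge structures and the symplectic form pulls back non-trivially. The local monodromy around $0$ is therefore trivial on the transcendental lattice of $Y_t$. It is finite on $\NS(Y_t)$, hence finite on $H^2(Y_t,\Q)$. By \cite{KLSV}, a projective degeneration of hyperk\"ahler manifolds with finite monodromy on $H^2$ becomes, after a finite base change, bimeromorphic to a smooth proper family with projective hyperk\"ahler fibres. Let $\mathcal Y$ be this family. Its fibres are of OG10-type, because birational hyperk\"ahler manifolds are deformation equivalent.

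Resolve $\mathcal X\dashrightarrow\mathcal Y$ by blowing up smooth centres in $\mathcal X$. The special fibre of the resolution, counted with multiplicities, has degree $2^{10}$ over $Y_0$. Its exceptional components are uniruled, so they cannot dominate $Y_0$. The remaining component is the strict transform of $X_0$, which has multiplicity one. This gives a map $X_0\dashrightarrow Y_0$ of degree $2^{10}$.

(b). As above, $\phi^*$ identifies the rational transcendental lattices of $Y$ and $X$. The latter is $T_\Q$, of rank $22$, so $Y$ has Picard number two. On a resolution of $\phi$, the pullback of a transcendental class $\alpha$ of $Y$ agrees with the pullback of $\phi^*\alpha$. Theorem~\ref{moduli}(c) then gives $q(\phi^*\alpha)^5=2^{10}q(\alpha)^5$, so $\frac12\phi^*$ is a rational isometry.

The lattices $T$ and $H^2(Y,\Z)$ have determinants $12$ and $-3$ \cite{Ra}. Hence the binary form on $\NS(Y)_\Q$ has determinant $-1$ modulo squares, and so it is isotropic. A projective manifold of OG10-type with a non-zero isotropic divisor class is birational to one with a Lagrangian fibration \cite{MO}.

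Finally, a deck transformation of $\phi$ is a birational self-map of $X$ that fixes the symplectic form. As the Picard number is one, it fixes $H$ and is an automorphism acting trivially on $H^2(X,\Z)$. For manifolds of $K3^{[5]}$-type, such an automorphism is the identity \cite{Be,HT}.
\end{proof}

\begin{rmk}
The number $24$ is forced by the construction. For a Mukai vector $w$ with $(v,w)=k$, the computation in Proposition~\ref{K} gives
\[
\operatorname{rk}K^+=\tfrac12(k^2+3k-w^2).
\]
This equals one exactly when $w^2+2=k(k+3)$, and the extensions then have class $kv$. We have used $k=2$.

For $k=1$, the vectors $v$ and $w$ span the lattice $A_2$ attached to cubic fourfolds, and both moduli spaces are fourfolds. The formulas in the proof of Proposition~\ref{special} then give degree $16$, and $7H$ in place of $8H$. These are the invariants of Voisin's self-map of the variety of lines \cite{Voi1,Am}. We record this only as a numerical check, and we do not claim that the two maps coincide.
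\end{rmk}

\begin{thebibliography}{KLSV18}

\bibitem[Am09]{Am} E. Amerik. A computation of invariants of a rational self-map. \emph{Ann. Fac. Sci. Toulouse Math.} 18, 2009.

\bibitem[AV15]{AV1} E. Amerik and M. Verbitsky. Rational curves on hyperk\"ahler manifolds. \emph{Int. Math. Res. Not.}, 2015.

\bibitem[AV20]{AV2} E. Amerik and M. Verbitsky. Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry. \emph{Int. Math. Res. Not.}, 2020.

\bibitem[Ap14]{Ap} A. Apostolov. Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected. \emph{Ann. Inst. Fourier} 64, 2014.

\bibitem[ASF15]{ASF} E. Arbarello, G. Sacc\`a and A. Ferretti. Relative Prym varieties associated to the double cover of an Enriques surface. \emph{J. Differential Geom.} 100, 2015.

\bibitem[BFQ79]{BFQ} P. Baum, W. Fulton and G. Quart. Lefschetz--Riemann--Roch for singular varieties. \emph{Acta Math.} 143, 1979.

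\bibitem[BM14a]{BM1} A. Bayer and E. Macr\`i. Projectivity and birational geometry of Bridgeland moduli spaces. \emph{J. Amer. Math. Soc.} 27, 2014.

\bibitem[BM14b]{BM2} A. Bayer and E. Macr\`i. MMP for moduli of sheaves on K3s via wall-crossing: nef and movable cones, Lagrangian fibrations. \emph{Invent. Math.} 198, 2014.

\bibitem[Be83]{Be} A. Beauville. Some remarks on K\"ahler manifolds with $c_1=0$. In \emph{Classification of algebraic and analytic manifolds}, Progr. Math. 39, 1983.

\bibitem[Br08]{Br} T. Bridgeland. Stability conditions on K3 surfaces. \emph{Duke Math. J.} 141, 2008.

\bibitem[Ch18]{Ch} H. Chen. The Voisin map via families of extensions. arXiv preprint, 2018.

\bibitem[EHK+]{JS} P. Engel, J. Hotchkiss, K. Kemboi, L. Marquand, A. Perry and S. Schreieder. Open problems in algebraic geometry arising from AI-assisted exploration. In \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

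\bibitem[Fl24]{Fl} S. Floccari. Sixfolds of generalized Kummer type and K3 surfaces. \emph{Compos. Math.} 160, 2024.

\bibitem[FF26]{FF} S. Floccari and L. Fu. The hyper-Kummer construction. arXiv:2607.07528.

\bibitem[Go26]{Go} T. Gong. On potential density of rational points on hyperk\"ahler varieties. arXiv:2611.00311.

\bibitem[HT13]{HT} B. Hassett and Y. Tschinkel. Hodge theory and Lagrangian planes on generalized Kummer fourfolds. \emph{Mosc. Math. J.} 13, 2013.

\bibitem[KLSV18]{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a and C. Voisin. Remarks on degenerations of hyper-K\"ahler manifolds. \emph{Ann. Inst. Fourier} 68, 2018.

\bibitem[La83]{La} H. Lange. Universal families of extensions. \emph{J. Algebra} 83, 1983.

\bibitem[LS06]{LS} M. Lehn and C. Sorger. La singularit\'e de O'Grady. \emph{J. Algebraic Geom.} 15, 2006.

\bibitem[MT07]{MT} D. Markushevich and A. Tikhomirov. New symplectic $V$-manifolds of dimension four via the relative compactified Prymian. \emph{Internat. J. Math.} 18, 2007.

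\bibitem[MZ16]{MZ} C. Meachan and Z. Zhang. Birational geometry of singular moduli spaces of O'Grady type. \emph{Adv. Math.} 296, 2016.

\bibitem[MO22]{MO} G. Mongardi and C. Onorati. Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type. \emph{Math. Z.} 300, 2022.

\bibitem[MRS18]{MRS} G. Mongardi, A. Rapagnetta and G. Sacc\`a. The Hodge diamond of O'Grady's six-dimensional example. \emph{Compos. Math.} 154, 2018.

\bibitem[OG99]{OG} K. O'Grady. Desingularized moduli spaces of sheaves on a K3. \emph{J. Reine Angew. Math.} 512, 1999.

\bibitem[Ra08]{Ra} A. Rapagnetta. On the Beauville form of the known irreducible symplectic varieties. \emph{Math. Ann.} 340, 2008.

\bibitem[Voi04]{Voi1} C. Voisin. Intrinsic pseudo-volume forms and $K$-correspondences. In \emph{The Fano Conference}, Univ. Torino, 2004.

\bibitem[Voi16]{Voi2} C. Voisin. Remarks and questions on coisotropic subvarieties and 0-cycles of hyper-K\"ahler varieties. In \emph{K3 surfaces and their moduli}, Progr. Math. 315, 2016.

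\end{thebibliography}

\end{document}
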